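\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\N}{\mathrm{N}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}
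\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}
\title{The prime geodesic theorem for arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the classical error term $O(x^{3/4})$ in the prime geodesic
theorem can be improved for every arithmetic Fuchsian group. We save an
arbitrary power of $\log x$ with no congruence hypothesis, and we obtain the
exponent $\frac8{11}$ for congruence groups over any totally real field.
\end{abstract}
\maketitle

\section{Introduction}
In this paper, we count closed geodesics on an arbitrary arithmetic
hyperbolic surface. For any cofinite Fuchsian group, the Selberg trace
formula yields the prime geodesic theorem with error $O(x^{3/4})$; see
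\cite{randol} and \cite[Thm.~10.5]{iwbook}. Iwaniec \cite{iw} was the first to
go below this bound, for the modular group. His exponent was lowered to
$\frac7{10}$ by Luo and Sarnak \cite{ls}, to $\frac{25}{36}$ by Soundararajan
and Young \cite{sy}, and recently to $\frac9{13}$ by Kaneko \cite{kaneko}.
Following Luo, Rudnick and Sarnak \cite{lrs} and Koyama \cite{koyama}, among
others, Acosta Reche \cite{ar1,ar2} has treated all congruence groups of norm
one units in quaternion algebras over $\Q$, with exponent $0.6935\ldots$

All of these results concern congruence groups defined over $\Q$. To our
knowledge, not even $o(x^{3/4})$ has been proved for the remaining arithmetic
groups. We remove both restrictions:
\begin{itemize}
\item We improve on $O(x^{3/4})$ for \emph{noncongruence} groups. This covers
every subgroup of finite index in $\PSL_2(\Z)$ and every Hurwitz surface.
\item For congruence groups over any totally real field we save a power of
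$x$. Examples are the $(2,3,7)$ triangle group and the group of the Klein
quartic.
\item We allow a twist by any representation with finite image, so the same
error terms hold in the Chebotarev theorem for closed geodesics.
\end{itemize}

The first point is the main one. The earlier proofs rest on Weil's bound and
on $L$-functions, and neither is available for a noncongruence character.
Instead, we average the character over translates of a geodesic by ideals of
its quadratic field. This leaves the sum over geodesics unchanged, as in
Linnik's ergodic method (see \cite{emv}). We then show that the values at
different translates behave like independent random variables. A high moment
makes the exceptional geodesics so rare that they are negligible even in
intervals too short for the trace formula to resolve. The principle that
Hecke conjugates of a noncongruence group are independent goes back to Serre
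and Berger \cite{berger}, and is also used in \cite{cdt}. We need it for many
conjugates at once, for cocompact groups, and with a spectral gap.

\subsection{Notation and statement of main results}
Let $F$ be a totally real field of degree $d$, with ring of integers $\fo$,
absolute norm $\N$ and real embeddings $t\mapsto t_1,\ldots,t_d$. Let $B$ be a
quaternion algebra over $F$ that is split at the first real place and ramified
at the others. For an order $\OO\subset B$ and a non-zero ideal
$\fm\subseteq\fo$, let $\OO^1(\fm)$ be the group of elements of $1+\fm\OO$ of
reduced norm $1$. A group $\Gamma\subset\PSL_2(\R)$ is \emph{arithmetic} if it
is commensurable with the image of some $\OO^1(\fm)$. It is a \emph{congruence
group} if, moreover, it contains such an image.

For hyperbolic $\gamma\in\Gamma$, let $\ell(\gamma)$ be its translation length
and $\gamma_0$ a generator of its centralizer. Given a finite-dimensional
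unitary representation $\rho$ of $\Gamma$, put
$$
\Psi_\Gamma(x,\rho)=\sum_{\ell(\gamma)\le\log x}\Tr\rho(\gamma)\,\ell(\gamma_0),
$$
the sum being over hyperbolic conjugacy classes. We write $s_j(1-s_j)$, with
$\frac12<s_j\le1$, for the eigenvalues below $\frac14$ of the Laplacian on
$L^2(\Gamma\backslash\HH,\rho)$, counted with multiplicity. The prime geodesic
theorem is the case $\rho=1$ of the following.

\begin{theorem}\label{thm:main1}
Let $\Gamma$ be any arithmetic Fuchsian group, and let $\rho$ have finite
image. Then, for every $A>0$,
$$
\Psi_\Gamma(x,\rho)=\sum_j\frac{x^{s_j}}{s_j}
+O_{\Gamma,\rho,A}\bigl(x^{\frac34}(\log x)^{-A}\bigr).
$$
\end{theorem}

\begin{theorem}\label{thm:main2}
Suppose in addition that $\ker\rho$ is a congruence group. Then, for every
$\varepsilon>0$,
$$
\Psi_\Gamma(x,\rho)=(\dim\rho^\Gamma)\,x
+O_{\Gamma,\rho,\varepsilon}\bigl(x^{\frac8{11}+\varepsilon}\bigr).
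$$
If $\vartheta\ge0$ is such that
$L(\frac12+i\tau,\chi)\ll(1+|\tau|)^{O(1)}\N\fd^{\vartheta+\varepsilon}$
for all quadratic Hecke characters $\chi$ of $F$, where $\fd$ is the conductor,
then $\frac8{11}$ may be replaced by $\frac23+\frac\vartheta3$.
\end{theorem}

\begin{remarks}\hspace{1pt}
\begin{enumerate}
\item Theorem~\ref{thm:main2} is of interest for $F\ne\Q$; for the groups
treated in \cite{ar2,kaneko}, those papers give smaller exponents. Our proof
follows the short interval method of Bykovskii \cite{byk} and \cite{sy}, and,
like \cite{ar2,kaneko}, it uses the quadratic large sieve. Under the
Lindel\"of hypothesis it gives the exponent $\frac23$, as for $\PSL_2(\Z)$.
\item We do not obtain a power saving for noncongruence groups, and the method
says nothing about non-arithmetic groups.
\end{enumerate}
\end{remarks}

\subsection{Outline of the paper}
Section~\ref{sec:tf} contains a form of the trace formula that is uniform in
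the representation, and an evaluation of its hyperbolic terms.
Section~\ref{sec:conj} treats the conjugates of a noncongruence quotient; the
results needed later are Propositions~\ref{prop:generic} and \ref{prop:gap}.
Theorems~\ref{thm:main1} and \ref{thm:main2} are deduced in
Section~\ref{sec:proofs}.

\section{The trace formula}\label{sec:tf}
We begin by fixing some groups. By \cite{borel}, $\Gamma$ lies in
$B^\times/F^\times$. A maximal order has finitely many $\Gamma$-conjugates, and
we take $\OO$ to be their intersection. Let $\Lambda$ be the lattice generated
by $\Gamma$ and the image of $\OO^1(\fo)$; it normalizes $\OO$. Let $N_0$ be
the normal core of $\ker\rho$ in $\Lambda$. Choose $\fn$ divisible by $3$ with
$N_0\OO^1(\fn)$ minimal, and set
$$
\Delta=\OO^1(\fn),\qquad\Delta(\fm)=\Delta\cap\OO^1(\fm),\qquad
\pi:\Delta\to Q=\Delta/(\Delta\cap N_0).
$$
Since $-1\notin\Delta$, we may regard $\Delta$ as a normal subgroup of
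$\Lambda$. By minimality,
\begin{equation}\label{eqn:dense}
\pi(\Delta(\fm))=Q\quad\mbox{for every }\fm.
\end{equation}
Induction from $\Gamma$ to $\Lambda$ changes neither $\Psi$ nor the $s_j$.
Hence it is enough to treat $\Psi=\Psi_\Lambda$ and an irreducible
representation $\rho$ of $\Lambda/(\Delta\cap N_0)$. Such a $\rho$ either is
trivial on $\Delta$ or has no $\Delta$-invariant vector. In the setting of
Theorem~\ref{thm:main2} we have $Q=1$, so only the first case occurs. From now
on, implied constants may depend on all of these data.

\begin{proposition}\label{prop:tf}
Let $M\subseteq\Lambda$ have index $q$, and let $\sigma$ be a subrepresentation
of $\ell^2(\Lambda/M)$. Then $\sigma$ has $O(q^2)$ parameters $s_j$. If
$g\in C_c^\infty(\R)$ is even, $g(0)=0$ and $h(r)=\int_\R g(u)e^{iru}\,du$, then
$$
\sum_\gamma\frac{\Tr\sigma(\gamma)\,\ell(\gamma_0)}{2\sinh(\ell(\gamma)/2)}
g(\ell(\gamma))=\sum_jh\bigl(i(s_j-\tfrac12)\bigr)
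+O\Bigl(q^2\sum_{k\ge0}4^k\sup_{r\ge2^k-1}|h(r)|\Bigr),
$$
with constants depending only on $\Lambda$.
\end{proposition}
\begin{proof}
We use the trace formula with unitary twist \cite{hejhal,venkov}. For any even
$g\in C_c^\infty(\R)$, it states that the left-hand side equals
$$
\sum_rh(r)-\frac1{4\pi}\int_\R h(r)\frac{\phi'}{\phi}\bigl(\tfrac12+ir\bigr)\,dr
-\mathcal{J},
$$
where $\frac14+r^2$ runs through the eigenvalues, $\phi$ is the scattering
determinant, and $\mathcal{J}$ collects the identity, elliptic and parabolic
terms. These terms are
$O\bigl(\dim\sigma\,(|h(0)|+\int|h(r)|(1+|r|)\,dr)\bigr)$, apart from
$g(0)\sum\log|1-\zeta|$, where $\zeta\ne1$ runs through the eigenvalues of
$\sigma$ at the parabolic generators. Each $\zeta$ is a root of unity of order
at most $q$, so
$$
\mathcal{J}\ll q^2\Bigl(|h(0)|+\int_\R|h(r)|(1+|r|)\,dr\Bigr).
$$
We also have (loc.\ cit.)
$$
-\frac{\phi'}{\phi}\bigl(\tfrac12+ir\bigr)=2\log b_\sigma
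+\sum_{\beta+i\tau}\frac{1-2\beta}{(\beta-\frac12)^2+(r-\tau)^2},
$$
summed over the poles of $\phi$. The poles with $\beta>\frac12$ are among the
$s_j$, with multiplicity. The number $b_\sigma$ is the first frequency of the
Dirichlet series in $\phi$. It is a product of $O(q)$ non-zero lower left
entries of elements of $\Lambda$, scaled at pairs of cusps, so
$\log b_\sigma\ge-O(q)$.

Fix an even $\omega\ge0$ with integral $1$ and very small support, and take
$h(r)=\widehat\omega(r/T)^2$ with $T\ge1$. Then there are no hyperbolic terms,
$\mathcal{J}\ll q^2T^2$ and $0\le g(0)\ll T$. Each $s_j$ contributes at least
$1$, and each pole with $\beta>\frac12$ at least $-\frac12$. All other
eigenvalues and poles contribute non-negatively, and $h\gg1$ on $[-T,T]$. Thus
there are $O(q^2)$ of the $s_j$, and the measure on $\R$ defined by the real
$r$ and the poles has total variation $O(q^2T^2)$ on $[-T,T]$. When $g(0)=0$
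the constant $b_\sigma$ contributes nothing, and the proposition follows.
\end{proof}

Fix a smooth $\kappa\ge0$ supported in $[0,1]$ with integral $1$, and put
$\kappa_T(v)=T\kappa(Tv)$.
\begin{corollary}\label{cor:smooth}
For $T\ge1$,
$$
\int_\R\Bigl(\Psi(xe^v,\rho)-\sum_j\frac{(xe^v)^{s_j}}{s_j}\Bigr)\kappa_T(v)\,dv
\ll x^{\frac12}T.
$$
\end{corollary}
\begin{proof}
Take $g(u)=2\sinh(|u|/2)\int_{|u|-\log x}^\infty\kappa_T(v)\,dv$, cut off
smoothly in a fixed neighbourhood of $0$ that contains no $\ell(\gamma)$.
Then $h(r)\ll x^{1/2}(1+|r|)^{-1}(1+|r|/T)^{-3}$ for real $r$, and
$h(i(s_j-\frac12))=s_j^{-1}\int(xe^v)^{s_j}\kappa_T(v)\,dv+O(x^{1/2})$.
\end{proof}

Next we group the hyperbolic terms by their traces. Let $G$ be the algebraic
group of norm one elements of $B$, and $\Ad$ the adeles of $F$. By strong
approximation, the closure of $\Delta$ in $G(\Ad_f)$ is a compact open subgroup
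$K=\prod K_\fp$. Represent each coset of $\Delta$ in $\Lambda$ by some
$c\in\OO$, of reduced norm $\nu$, say. Let $\Sigma$ be a finite set of primes
containing those of norm less than $9$ and those dividing $2\fn$, the
discriminant of $\OO$ or one of the $\nu$.

Fix $c$. For $t\in\fo$, put $D=t^2-4\nu$. Let $\mu(t)$ be the sum, over the
$\Delta$-conjugacy classes of hyperbolic $\gamma\in c\Delta\subset B$ of reduced
trace $t$, of the translation length of a generator of the centralizer of
$\gamma$ in $\Delta$. The $\Delta$-classes inside one $\Lambda$-class then have
total weight $[\Lambda:\Delta]\ell(\gamma_0)$, and
$|t_1|=2\sqrt{\nu_1}\cosh(\ell(\gamma)/2)$. We have $\mu(t)=0$ unless $D$ is a
non-square and $D_1>0>D_2,\ldots,D_d$, which we now assume.

Let $E=F(\sqrt D)$, with quadratic character $\chi$ and relative discriminant
$\fd$. For $\ff^2\mid D$, let $\chi_{D,\ff}$ be the restriction of $\chi$ to
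ideals coprime to $\Sigma$ and to $D\ff^{-2}$, and set
$$
\mathcal{L}(t)=\sum_{\substack{\ff^2\mid D\\(\ff,\Sigma)=1}}
\frac{L(1,\chi_{D,\ff})}{\N\ff}.
$$

\begin{proposition}\label{prop:hyp}
There are an integer $e$ and bounded functions $\delta_\fp\ge0$ on
$\{t\in\fo_\fp:D\ne0\}$, for $\fp\in\Sigma$, with the following properties.
Each $\delta_\fp$ is constant on every class $t+\fp^{\ord_\fp(D)+e}$. With
$\delta=\prod\delta_\fp$, we have
$$
\mu(t)=|\N D|^{\frac12}\delta(t)\mathcal{L}(t)
$$
if $E/F$ ramifies at a prime outside $\Sigma$, and $\mu(t)$ is at most twice
the right-hand side in all cases.
\end{proposition}
\begin{proof}
For each prime $\fp$, choose $\gamma\in B_\fp$ of trace $t$ and norm $\nu$. Let
$O_\fp$ be the volume of the set of $g\in E_\fp^\times\backslash B_\fp^\times$
with $g^{-1}\gamma g\in cK_\fp$, where unit groups of maximal orders have volume
$1$. If there is no such $\gamma$, put $O_\fp=0$. Write
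$\ord_\fp(D)=\ord_\fp(\fd)+2a$ and $\delta_\fp=\N\fp^{-a}L_\fp(1,\chi)O_\fp$.

When $B_\fp$ is split and $cK_\fp$ is replaced by a maximal order, the orbital
integral is the usual sum of unit indices over the orders containing $\gamma$,
namely
$$
1+\sum_{i=1}^a\N\fp^i\Bigl(1-\frac{\chi(\fp)}{\N\fp}\Bigr).
$$
For $\fp\notin\Sigma$ this equals $O_\fp$, so
$\delta_\fp=\sum_{i<a}\N\fp^{-i}+\N\fp^{-a}L_\fp(1,\chi)$, which is the Euler
factor of $\mathcal{L}(t)$. For split $\fp\in\Sigma$ it is an upper bound, and
for ramified $\fp$ we have $O_\fp\ll1$ by compactness. Hence $\delta_\fp$ is
bounded. If $t'\equiv t\pmod{\fp^{\ord_\fp(D)+e}}$ with $e$ large, then
$t'^2-4\nu=s^2D$ with $s$ close to $1$. The map
$\gamma\mapsto\frac{t'}2+s(\gamma-\frac t2)$ commutes with conjugation and
preserves membership of $cK_\fp$, so $\delta_\fp(t')=\delta_\fp(t)$.

If $E$ does not embed in $B$ then some $\delta_\fp$ vanishes, and there is
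nothing more to prove. Otherwise we argue as in \cite{ll}. Let $f$ be the
product of a compactly supported $f_1\ge0$ at the first real place, the
constant $1$ at the others, and the characteristic function of $cK$. Put
$k(g)=\sum f(g^{-1}\gamma g)$, summed over all $\gamma\in B$ of trace $t$ and
norm $\nu$; these form one $B^\times$-class. For $g\in B^\times(\Ad)$, let
$$
k_0(g)=\int_{G(F)\backslash G(\Ad)}k(ug)\,du.
$$
By strong approximation and unfolding, $k_0(1)$ is a constant times
$\mu(t)O_1$, where $O_1$ is the orbital integral of $f_1$. We choose $f_1$ so
that $O_1>0$.

Now $k_0(g)$ depends only on the reduced norm of $g$ in a fixed finite quotient
of $\Ad^\times/F^\times\Ad^{\times2}$, whose characters $\omega$ are unramified
at the primes outside $\Sigma$. On unfolding, its Fourier coefficient at
$\omega$ has as a factor the integral of $\omega\circ\N_{E/F}$ over
$E^\times\Ad^\times\backslash\Ad_E^\times$. It therefore vanishes unless
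$\omega\in\{1,\chi\}$. Since $k_0\ge0$, the coefficient at $\chi$, if it
occurs, is bounded by that at $1$. By the class number formula, the latter is a
constant times
$$
\N\fd^{\frac12}L(1,\chi)\,O_1\prod_\fp O_\fp
=O_1|\N D|^{\frac12}\delta(t)\mathcal{L}(t).
$$
The constants are independent of $t$, and we absorb them into $\delta$.
\end{proof}

Since $L(1,\chi)\ll\log(2\N\fd)$, and $\mathcal{L}(t)/L(1,\chi)$ is a product of
factors $1+O(\N\fp^{-1})$ over $\fp\mid D$ and $\fp\in\Sigma$, we obtain
\begin{equation}\label{eqn:mubound}
\mu(t)\ll x^{\frac12}(\log x)^2\quad\mbox{for }|t_1|\ll x^{\frac12}.
\end{equation}
To count traces, note that a box in $\R^d$ with sides parallel to the axes and
volume less than $\N\fa$ contains at most one point of any coset of the
fractional ideal $\fa$. Hence, for such a box $\mathcal{B}$ of any volume,
\begin{equation}\label{eqn:box}
\#\bigl(\mathcal{B}\cap(t+\fa)\bigr)\ll1+\frac{\operatorname{vol}\mathcal{B}}{\N\fa}.
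\end{equation}
The term $1$ may be dropped when $\mathcal{B}$ is centred at $0$ and we count
the non-zero points of $\fa$.

\section{Conjugates of a noncongruence quotient}\label{sec:conj}
Throughout this section we assume that $Q\ne1$. For $\fp\notin\Sigma$ we have
$K_\fp=\SL_2(\fo_\fp)$. This group fixes a vertex $o_\fp$ of the Bruhat--Tits
tree and is transitive on each sphere about it. Let $V$ be the set of tuples
$v=(v_\fp)_{\fp\notin\Sigma}$ with $v_\fp$ at even distance from $o_\fp$ and
$v_\fp=o_\fp$ for almost all $\fp$. The groups
$$
\Delta^*=\{g\in G(F):g\in K_\fp\mbox{ for all }\fp\in\Sigma\}
\quad\mbox{and}\quad\Lambda^*=\Lambda\Delta^*
$$
act transitively on $V$, and the stabilizers of $o=(o_\fp)$ are $\Delta$ and
$\Lambda$. For a homomorphism $\alpha$ defined on $\Delta$ or $\Lambda$ and
$v=go$ with $g\in\Delta^*$, put $\alpha^v(\gamma)=\alpha(g^{-1}\gamma g)$. This
is a homomorphism on the stabilizer of $v$, well defined up to conjugation.

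Let $\mathcal{A}$ be the finite set of surjections $\alpha:\Delta\to S$ that
factor through $Q$, where $S$ runs through representatives of the isomorphism
classes of simple groups. Given distinct primes
$\fp_1,\ldots,\fp_b\notin\Sigma$, choose a vertex at distance $2$ from each
$o_{\fp_i}$. For $I\subseteq\{1,\ldots,b\}$, let $v_I\in V$ be obtained from $o$
by substituting the chosen vertices for $i\in I$. If $S=\Z/p\Z$, we call
$(\fp_1,\ldots,\fp_b)$ \emph{$\alpha$-generic} if
$$
\partial\alpha=\sum_I(-1)^{|I|}\alpha^{v_I}
$$
does not vanish identically on any $\Delta(\fm)$ in its domain. If $S$ is
non-abelian, we call the single prime $\fp_1$ \emph{$\alpha$-generic} if
$(\alpha,\alpha^{v_{\{1\}}})$ maps every such $\Delta(\fm)$ onto $S\times S$.
The choice of vertices is immaterial, since $\Delta$ permutes the choices
transitively.

\begin{lemma}\label{lem:csp}
Let $\alpha\in\mathcal{A}$. If $S$ is non-abelian, there is an $\alpha$-generic
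prime. If $S$ is abelian, there is an $\alpha$-generic $b$-tuple for every $b$.
\end{lemma}
\begin{proof}
Let $\widehat G$ be the completion of $G(F)$ with respect to the subgroups of
finite index in $\Delta$, and let $\CC=\ker(\widehat G\to G(\Ad_f))$ be the
congruence kernel. It is the intersection of the closures of the $\Delta(\fm)$,
so $\alpha(\CC)=S$ by \eqref{eqn:dense}. For a finite set of primes
$R\supseteq\Sigma$, write $G(\Ad_f)=G_R\times G^R$, where $G_R$ is the product
over $R$. We use two theorems of Prasad and Rapinchuk.
\begin{enumerate}
\item Every subgroup of finite index in $G(F)\cap(K_R\times G^R)$ is a
congruence subgroup, and so contains some $\Delta(\fm)$. This is the semi-local
case in \cite{pr16}; the Margulis--Platonov conjecture assumed there is known
for $G$ (see \cite[\S3.5]{prsurvey}).
\item Every topological central extension of $G(\Ad_f)$ by $\R/\Z$ that splits
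over $G(F)$ is trivial. This holds because $\SL_2(\R)$ is not simply connected;
see \cite{pr96} and \cite[Thm.~3]{prsurvey}.
\end{enumerate}
Let $\widehat H\subset\widehat G$ be the preimage of $K_R\times G^R$. By (1),
\begin{equation}\label{eqn:csp}
\mbox{every continuous homomorphism from $\widehat H$ to a profinite group
kills $\CC$.}
\end{equation}

The group $G(\Ad_f)$ acts on the open normal subgroups of $\CC$ and on its
characters. Let $h_\fp=\diag(\varpi,\varpi^{-1})$, with $\varpi$ a uniformizer
at $\fp\notin\Sigma$. It moves $o_\fp$ a distance $2$, and together with $K_\fp$
it generates $G(F_\fp)$.

Suppose that $S$ is non-abelian. The kernel of $\alpha|_\CC$ is fixed by $K$. If
it were fixed by every $h_\fp$, then conjugation would give a homomorphism
$\widehat H\to\operatorname{Aut}S$ (with $R=\Sigma$) contradicting
\eqref{eqn:csp}. For a prime with $h_\fp$ moving the kernel,
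$(\alpha,\alpha^{h_\fp o})$ maps $\CC$ onto $S\times S$, as required.

Now let $S=\Z/p\Z$. We claim that any non-zero continuous homomorphism
$\beta:\CC\to S$ is moved by $G(F_\fp)$ for infinitely many $\fp$. Granting
this, we can choose $\fp_1,\fp_2,\ldots$ in turn so that
$\prod_{i\le b}(1-h_{\fp_i})\,\alpha|_\CC\ne0$, because each partial product is
fixed by $K_\fp$ for the primes not yet used. This product is
$\partial\alpha|_\CC$, so the lemma follows.

If the claim fails then some $G^R$ fixes $\beta$, and hence all of its
translates. Let $\EE$ and $\overline\CC$ be the quotients of $\widehat G$ and
$\CC$ by the common kernel of these translates. Let $\EE_R,\EE^R\subset\EE$ be
the preimages of $G_R,G^R$, so that $\overline\CC$ is central in $\EE^R$. Let
$\mathcal{D}$ be the closed commutator subgroup of $\EE^R$. As $G^R$ is
topologically perfect, $\EE^R=\mathcal{D}\overline\CC$, so the image of
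$\widehat H$ in $\EE/\mathcal{D}$ is profinite. Thus
$\overline\CC\subseteq\mathcal{D}$, by \eqref{eqn:csp}. For $y\in\EE_R$, the map
$z\mapsto[y,z]$ is a homomorphism from $\EE^R$ to the abelian group
$\overline\CC$, so $y$ commutes with $\mathcal{D}$. Hence $\overline\CC$ is
central in $\EE$. By (2), $\beta$ extends to a continuous character
$\EE\to\R/\Z$. This has finite order, since $G(\Ad_f)$ has finite topological
abelianization. So $\beta=0$ by \eqref{eqn:csp}, a contradiction.
\end{proof}

The lemma gives no control on the size of the primes. We recover that from the
action of a class group.

\begin{proposition}\label{prop:generic}
Let $\alpha\in\mathcal{A}$. If $S$ is non-abelian, the $\alpha$-generic primes
contain a set of positive density. If $S$ is abelian and $b\ge2$, there are
sets $\mathcal{P}_1,\ldots,\mathcal{P}_b$ of positive density such that every
tuple of distinct primes in $\prod\mathcal{P}_i$ is $\alpha$-generic.
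\end{proposition}
\begin{proof}
Take $\fp_1,\ldots,\fp_b$ from Lemma~\ref{lem:csp}, with $b=1$ in the
non-abelian case, and define $v_I$ using the vertices $h_{\fp_i}o$. Consider
$\gamma\in\Delta$ that is diagonal modulo each $\fp_i^2$, with distinct
eigenvalues modulo $\fp_i$, and has irreducible characteristic polynomial
modulo one further prime. These conditions hold on a coset of some
$\Delta(\fm)$. We may therefore also arrange that
\begin{equation}\label{eqn:witness}
\partial\alpha(\gamma)\ne0,\quad\mbox{respectively}\quad
\alpha(\gamma)=1\ne\alpha^{v_{\{1\}}}(\gamma).
\end{equation}

Let $\mathbb{T}\subset G$ be the norm one torus of the field $E=F(\gamma)$. For
$\tau\in\mathbb{T}(\Ad_f)$, write $\tau\in gK$ with $g\in G(F)$. Then
$g^{-1}\gamma g\in\Delta$, and the conjugacy class $a(\tau)$ of
$\alpha(g^{-1}\gamma g)$ depends only on the image of $\tau$ in the finite group
$$
\mathrm{Cl}=\mathbb{T}(F)\backslash\mathbb{T}(\Ad_f)/(\mathbb{T}(\Ad_f)\cap K).
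$$
In the tree at $\fp_i$, the fixed set of $\gamma$ is a line through $o$ and
$h_{\fp_i}o$. Hence $h_{\fp_i}o=\tau_io$, where $\tau_i=y_i/\overline{y_i}$ and
$y_i$ is a uniformizer at one of the primes of $E$ above $\fp_i$. Thus
$\alpha^{v_I}(\gamma)=a(\prod_{i\in I}\tau_i)$.

The map $y\mapsto y/\overline y$ from the finite ideles of $E$ to $\mathrm{Cl}$
factors through a ray class group. Let $\mathcal{P}_i$ consist of the
sufficiently large primes of $F$ that split in $E$ and lie below a prime in the
ray class of $y_i$. This set has positive density. At distinct primes
$\fp_i'\in\mathcal{P}_i$ the fixed line of $\gamma$ again passes through $o$,
and we get elements $\tau_i'$ with the same classes as the $\tau_i$. So
\eqref{eqn:witness} holds for these primes and the vertices $\tau_i'o$. We now
work with them and drop the dashes.

In the non-abelian case, \eqref{eqn:witness} shows that
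$(\alpha,\alpha^{v_{\{1\}}})$ is onto $S\times S$. The image of $\Delta(\fm)$ is
a normal subgroup that projects onto both factors, so it is $S\times S$ too.

In the abelian case, suppose that $\partial\alpha$ vanishes on some
$\Delta(\fm)$. Then it extends to a continuous character of the stabilizer in
$K$ of all the $v_I$. Let $K'$ be the factor of this stabilizer away from
$\fp_1$, and $\psi$ the restriction of the character to $K'$. Write
$\partial\alpha=\beta^o-\beta^{v_{\{1\}}}$, where $\beta$ is the alternating sum
over $I\subseteq\{2,\ldots,b\}$. The group $G(F)\cap(G(F_{\fp_1})\times K')$ is
transitive on ordered pairs $(v,v')$ of even vertices at distance $2$ in the
tree at $\fp_1$. Conjugating by it, we see that each $\beta^v-\beta^{v'}$ also
extends continuously, with the same restriction $\psi$ to $K'$. For three
vertices at mutual distance $2$, the identity
$$
(\beta^v-\beta^{v'})+(\beta^{v'}-\beta^{v''})=\beta^v-\beta^{v''}
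$$
gives $\psi=0$. The same argument with $\fp_2$ in place of $\fp_1$ disposes of
the remaining factor. Hence $\partial\alpha=0$, contrary to
\eqref{eqn:witness}.
\end{proof}

We turn to spectral gaps. Fix a finite symmetric generating set of $\Delta$
containing $1$. For $M\subset\Delta$ of finite index, let $\gap(M)$ be the
minimum of $\max_s\|sf-f\|^2$ over unit vectors $f\in\ell^2(\Delta/M)$ of mean
zero, where $s$ runs through the generators. Let $\lambda(M)$ be the bottom of
the spectrum of $M\backslash\HH$ on functions of mean zero. The first part of
the next lemma is a form of the comparison in \cite{brooks}.

\begin{lemma}\label{lem:graph}\hspace{1pt}
\begin{enumerate}
\item We have $\min(1,\lambda(M))^2\ll\gap(M)\ll\lambda(M)$.
\item We have $\gap(\Delta(\fm))\gg1$. Hence $\Delta(\fm)$ has generators and
coset representatives of word length $O(\log[\Delta:\Delta(\fm)])$.
\item Let $\WW\subset\Delta(\fm)$ be a finite set of words of length at most
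$l$, and let $Z\ge1$. Suppose that $\|f\|^2\le Z\sum_{w\in\WW}\|wf-f\|^2$ for
all $f\in\ell^2(\Delta/M)$ with mean zero on each orbit of $\Delta(\fm)$. Then
$\gap(M)\gg(Z|\WW|l^2)^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
View functions on $M\backslash\HH$ as equivariant maps $\HH\to\ell^2(\Delta/M)$.
Apply the Poincar\'e inequality on a fixed connected finite union of translates
of a fundamental polygon, including its translates by the generators. It shows
that a map of norm $1$ and energy $\lambda$ is within $O(\sqrt\lambda)$ of a
constant vector there. The generators move this vector by $O(\sqrt\lambda)$, so
$\gap(M)\ll\lambda(M)$. Conversely, glue the translates of a vector realizing
$\gap(M)$ by a fixed partition of unity, independent of the height in the
cusps, and cut off at height $Y$. If $\gap(M)$ is small, the result has norm
$\gg1$ and energy $O(Y\gap(M)+Y^{-1})$. Taking $Y=\gap(M)^{-1/2}$ proves (1).

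By the Jacquet--Langlands correspondence and the bound towards the Ramanujan
conjecture in \cite{bb},
\begin{equation}\label{eqn:selberg}
\lambda(\Delta(\fm))\ge\tfrac14-\bigl(\tfrac7{64}\bigr)^2.
\end{equation}
This gives (2), by the diameter bound for expanders and Schreier's lemma. For
(3), the $\Delta(\fm)$-invariant vectors and their orthogonal complement are
both $\Delta$-stable. We use (2) on the former, and
$\|wf-f\|\le l\max_s\|sf-f\|$ on the latter.
\end{proof}

We also need two standard facts on direct powers; for the second, compare
\cite{bs}.
\begin{lemma}\label{lem:power}\hspace{1pt}
\begin{enumerate}
\item Every proper subgroup of $Q^n$ lies in one of the following
$e^{O(n)}$ subgroups:
\begin{enumerate}
\item[(a)] $\{y:y_i\in Q'\}$, for a proper subgroup $Q'\subset Q$;
\item[(b)] $\{y:\alpha(y_i)=\alpha'(y_k)\}$, for $i\ne k$ and
$\alpha,\alpha'\in\mathcal{A}$ with the same non-abelian image;
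\item[(c)] the kernel of a non-zero homomorphism $Q^n\to\Z/p\Z$.
\end{enumerate}
\item Every connected Cayley graph of $Q^n$ has diameter at most $(2n)^{C_1}$,
where $C_1$ depends only on $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), we may assume by induction that the subgroup projects onto $Q^{n-1}$
and onto the last factor. By Goursat's lemma, there are surjections from these
two groups to one simple group that agree on the subgroup. If the simple group
is abelian, we are in case (c). If not, the surjection from $Q^{n-1}$ factors
through one coordinate, and we are in case (b).

For (2), Schreier's lemma and a composition series of $Q$ reduce us to a simple
group $Q$. The abelian case is clear. In the non-abelian case, fix $i$. For
$k\ne i$, words of bounded length realize any value in coordinate $i$ together
with $1$ in coordinate $k$. Every element of $Q$ is a product of boundedly many
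commutators. So we can double the number of coordinates required to be $1$ at
the cost of a bounded factor in length. Thus each element of the $i$th factor
has length at most $(2n)^{O(1)}$.
\end{proof}

Fix $b\ge2$. By a \emph{system} we mean a family
$P=(\fp_{\alpha,i})_{\alpha\in\mathcal{A},\,i\le b}$ of distinct primes outside
$\Sigma$, such that $(\fp_{\alpha,1},\ldots,\fp_{\alpha,b})$ is $\alpha$-generic
for abelian $\alpha$, and each $\fp_{\alpha,i}$ is $\alpha$-generic for
non-abelian $\alpha$. Choose a ray from $o_\fp$ for each $\fp\in P$. For
$j\in\{1,\ldots,J\}^b$, let $v(j)\in V$ lie at distance $2j_i$ along the ray at
each $\fp_{\alpha,i}$, and agree with $o$ outside $P$. These $J^b$ vertices are
fixed by
$$
\Delta'=\Delta(\fm),\qquad\fm=\prod_{\fp\in P}\fp^{2J}.
$$

\begin{proposition}\label{prop:gap}
There is a constant $C_0$, depending only on $Q$, such that the following holds
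once $J$ is large in terms of $b$. Let $P$ be a system of primes of norm at most
$(\log J)^3$, and let $v_1,\ldots,v_n$ be distinct vertices of the form $v(j)$,
with $n\le2J$. Then
$$
\theta=(\pi^{v_1},\ldots,\pi^{v_n}):\Delta'\to Q^n
$$
is surjective, and $\lambda(\ker\theta)\ge J^{-C_0}$.
\end{proposition}
\begin{proof}
In this proof implied constants may depend on $b$, but exponents may not. Note
that $[\Delta:\Delta(\fm^2)]=J^{o(J)}$.

We first treat a \emph{cluster}, meaning a set $U$ of at most $2^b$ vertices
that agree with $o$ outside $P$ and are, in each coordinate, within distance
$2J$ of $o$ and within distance $2$ of some fixed $v(j)=go$. Put
$\theta_U=(\pi^v)_{v\in U}$, defined on $\Delta'$. Let $N'$ be the common kernel
of the $\pi^{g^{-1}v}$, $v\in U$, on $\Delta(\prod_{\fp\in P}\fp^2)$. Then
$[\Delta:N']\le J$ and
$$
g^{-1}(\ker\theta_U)g\supseteq M':=N'\cap\Delta(\fm^2).
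$$
Among the generators of $\Delta(\fm^2)$ of length $O(J^2)$, we can choose at
most $J$ that generate a group with the same orbits on $\Delta/N'$. These orbits
have at most $J$ points, so Lemma~\ref{lem:graph}(3) applies with $Z=J^2$ and
gives $\gap(M')\gg J^{-7}$. Since $\lambda$ is invariant under conjugation, two
applications of Lemma~\ref{lem:graph}(1) yield
\begin{equation}\label{eqn:cluster}
\gap(\ker\theta_U)\gg J^{-14}.
\end{equation}

Let $w_0$ be a random product of $J^{17}$ generators, conditioned to lie in
$\Delta'$. Let $a$ be chosen independently and uniformly from a set of
representatives for $\Delta/\Delta'$ of length $O(J^2)$, and put
$w=a^{-1}w_0a$. For each $u\in\Delta$, the following hold.
\begin{itemize}
\item For every cluster $U$, the element $\theta_U(u^{-1}wu)$ is uniformly
distributed on $\theta_U(\Delta')$, up to a factor $1+o(1)$. Indeed, by
\eqref{eqn:cluster} the walk on $\Delta/\ker\theta_U$, from any starting point,
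is uniform up to an error $e^{-c_1J^3}$ with $c_1>0$.
\item The $\Delta'$-conjugacy classes of $w$ and $u^{-1}wu$ have the same
distribution.
\end{itemize}
We claim that there is $\eta>0$, depending only on $b$ and $Q$, such that
\begin{equation}\label{eqn:escape}
\Pr\bigl(\theta(u^{-1}wu)\notin H\bigr)\ge\eta
\end{equation}
for all $u\in\Delta$ and all $H$ listed in Lemma~\ref{lem:power}(1). For type
(a), this follows from the first property, since $\pi^v(\Delta')=Q$ by
\eqref{eqn:dense}. For the other types we use conjugation-invariant events, so
by the second property we may take $u=1$.

Given $v=v(j)$ and $\alpha\in\mathcal{A}$, choose $u_i\in\Delta$ as follows. At
$\fp_{\alpha,i}$ it fixes the first $2j_i-1$ edges of the ray and moves the
next, and at the other $\fp\in P$ it is $1$ modulo $\fp^{2J}$. Then $u_i$ fixes
every $v(j')$ with $j_i'<j_i$, and it moves $v$ a distance $2$ in one
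coordinate.

For type (b), the condition defining $H$ is $\alpha^v=\alpha'^{v'}$, where
$v=v(j)$, $v'=v(j')$ and, by symmetry, $j_i'<j_i$ for some $i$. As
$\fp_{\alpha,i}$ is generic, $(\alpha^v,\alpha^{u_iv})$ maps $\Delta'$ onto
$S\times S$. So $\alpha^v(w)=1\ne\alpha^v(u_i^{-1}wu_i)$ with probability at
least $\frac1{2|S|}$. On the other hand, $\alpha'^{v'}(w)$ and
$\alpha'^{v'}(u_i^{-1}wu_i)$ are conjugate. In that event, therefore, exactly
one of $\alpha^v,\alpha'^{v'}$ is trivial at $w$ or exactly one is trivial at
$u_i^{-1}wu_i$. The two alternatives are equally likely, which gives
\eqref{eqn:escape} with $\eta=\frac1{4|S|}$.

For type (c), $H$ is defined by the vanishing of
$\beta=\sum_k\alpha_k^{v_k}$. Among the non-zero terms, choose $\alpha^v$ with
$v=v(j)$ and $j_1+\cdots+j_b$ maximal. Every other vertex that occurs is then
fixed by some $u_i$. With $u_I=\prod_{i\in I}u_i$, the other terms cancel in
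pairs in the alternating sum
$$
\sum_I(-1)^{|I|}\beta(u_I^{-1}wu_I)=\sum_I(-1)^{|I|}\alpha^{u_Iv}(w).
$$
The vertices $u_Iv$ form a cluster, and the right-hand side is a
$\Delta^*$-conjugate of $\partial\alpha$, evaluated at $w$. By genericity it is
non-zero with probability at least $\frac13$. Hence $\beta(w)\ne0$ with
probability at least $2^{-b}/3$. This proves \eqref{eqn:escape}.

Now let $\WW$ consist of $J^3$ independent copies of $w$. There are at most
$e^{J^2}$ pairs $(H,u)$, with $u$ one of our coset representatives, and
$e^{J^2}(1-\eta)^{J^3}<1$. So for some choice of $\WW$, the set
$\theta(u^{-1}\WW u)$ generates $Q^n$ for every $u$. In particular, $\theta$ is
surjective. Identify the orbit $u\Delta'/\ker\theta$ with $Q^n$. Then $w$ acts
on it as left multiplication by $\theta(u^{-1}wu)$. By
Lemma~\ref{lem:power}(2), we may apply Lemma~\ref{lem:graph}(3) with
$Z=(4J)^{2C_1}$ and $l\ll J^{17}$. Thus
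$\lambda(\ker\theta)\gg J^{-2C_1-37}$, and we take $C_0=2C_1+38$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
\subsection{Proof of Theorem~\ref{thm:main1}}
If $\rho$ is trivial on $\Delta$, the result follows from \eqref{eqn:selberg}
and Theorem~\ref{thm:main2}, which is proved independently below. So assume that
$\rho$ has no $\Delta$-invariant vector. Put $L=\log x$, let
$0\le y\le2x^{3/4}L^A$, and for a class function $f$ on $\Lambda$ write
$$
\langle f\rangle=\sum_{x<e^{\ell(\gamma)}\le x+y}f(\gamma)\ell(\gamma_0).
$$
We will show that, uniformly in $y$,
\begin{equation}\label{eqn:goal}
\langle\Tr\rho\rangle\ll x^{\frac34}L^{-A}.
\end{equation}
The theorem then follows from Corollary~\ref{cor:smooth} with $T=x^{1/4}L^{-A}$.
Indeed, \eqref{eqn:goal} allows us to replace $\Psi(xe^v,\rho)$ by
$\Psi(x,\rho)$, and $(xe^v)^{s_j}-x^{s_j}\ll x^{s_j}/T$ is negligible because
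$s_j<1$.

By \eqref{eqn:mubound} and \eqref{eqn:box},
\begin{equation}\label{eqn:mass}
\langle1\rangle\ll x^{\frac34}L^{A+2}.
\end{equation}
Let $J=\lfloor L^{1/(C_0+2)}\rfloor$, and fix an integer $b$ with
$\frac b4-\frac32\ge(C_0+2)(2A+3)$. It is here that we need $C_0$ to be
independent of $b$.

Say that $\gamma\in\Lambda^*$ \emph{splits} at $\fp\notin\Sigma$ if its fixed
set in the tree is a line, and at a system if it splits at all of its primes.
For $\gamma\in c\Delta$ of trace $t$, splitting at $\fp$ means that $t^2-4\nu$
is a non-zero square modulo $\fp$. This holds for at least
$(\N\fp-3)/2\ge\N\fp/3$ residues $t$. Let $m=\lceil C_2\log L\rceil$. By
Proposition~\ref{prop:generic}, there are pairwise disjoint systems
$P_1,\ldots,P_m$ whose primes have norm $O(m\log m)$, and hence at most
$(\log J)^3$. The product of all these primes has norm $x^{o(1)}$. So by
\eqref{eqn:mubound} and \eqref{eqn:box}, the $\gamma$ that split at none of the
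systems contribute
$$
\ll x^{\frac34}L^{A+2}\bigl(1-3^{-b|\mathcal{A}|}\bigr)^m
$$
to \eqref{eqn:goal}. This is acceptable if the constant $C_2$ is large enough.
Now fix one of the systems, $P$, and let $1_P$ be the indicator function of
those $\gamma$ for which $P$ is the first system at which $\gamma$ splits. It is
invariant under conjugation by $\Lambda^*$.

Suppose that $\gamma\in\Lambda$ splits at $P$. Each of the $2^{|P|}$ ways
$\omega$ of orienting its fixed lines gives rays from $o$, and hence vertices
$v_\omega(j)$ fixed by $\gamma$. Define
$$
\Phi_\omega(\gamma)=\frac1{J^b}\sum_j\Tr\rho^{v_\omega(j)}(\gamma),\qquad
\Phi=\frac1{2^{|P|}}\sum_\omega\Phi_\omega,\qquad
\Theta=\frac1{2^{|P|}}\sum_\omega|\Phi_\omega|^{2J}.
$$
For other $\gamma$ put $\Phi=\Theta=0$. Then $\Phi$ and $\Theta$ are class
functions, and $|\Phi|^{2J}\le\Theta$.

\begin{lemma}\label{lem:transport}
We have $\langle1_P\Tr\rho\rangle=\langle1_P\Phi\rangle$.
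\end{lemma}
\begin{proof}
Consider triples $(\gamma,v,v')\in\Lambda^*\times V\times V$ such that $\gamma$
fixes $v$ and $v'$, $1_P(\gamma)=1$ and $x<e^{\ell(\gamma)}\le x+y$. We require
also that $v$ and $v'$ agree outside $P$, and that for some
$j\in\{1,\ldots,J\}^b$ their distance at each $\fp_{\alpha,i}$ is $2j_i$. The
stabilizer of a triple in $\Lambda^*$ is infinite cyclic. Weight each
$\Lambda^*$-orbit by the translation length of a generator of that stabilizer.

We may take $v=o$, and $\gamma$ in a set of representatives for the classes of
$\Lambda$. There are then $2^{|P|}J^b$ choices of $v'$. An orbit of $\gamma_0$
on these, of size $k$, has weight $k\ell(\gamma_0)$. Hence the weighted sums of
$\Tr\rho^v(\gamma)$ and of $\Tr\rho^{v'}(\gamma)$ are $2^{|P|}J^b$ times the two
sides of the lemma. They are equal, since we may exchange $v$ and $v'$.
\end{proof}

\begin{lemma}\label{lem:moment}
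We have $\langle\Theta\rangle\ll x^{3/4}J^{(3-b/2)J}$.
\end{lemma}
\begin{proof}
Since $\Theta\ge0$, we may lengthen the interval. Put $T'=x^{1/4}J^{-bJ/2}$,
which is $x^{1/4-o(1)}$. Fix a non-negative $\psi\in C_c^\infty(\R)$ with
$\psi\ge2$ on $[0,1]$, and set
$$
[f]=\sum_\gamma f(\gamma)\ell(\gamma_0)
\frac{x^{1/2}\,\psi\bigl(T'(\ell(\gamma)-L)\bigr)}{2\sinh(\ell(\gamma)/2)}.
$$
Then $\langle\Theta\rangle\le[\Theta]$. For $\sigma$ and $q$ as in
Proposition~\ref{prop:tf}, and any $s\in[\frac12,1]$ bounding the $s_j$ of
$\sigma$, that proposition gives
\begin{equation}\label{eqn:wide}
[\Tr\sigma]\ll q^2\Bigl(\frac{x^s}{T'}+x^{\frac12}T'\Bigr)
=q^2x^{\frac34}\bigl(x^{s-1}J^{bJ/2}+J^{-bJ/2}\bigr).
\end{equation}
In particular, $[1]\ll x^{3/4}J^{bJ/2}$.

Expand $\Theta$ as an average over $\omega$ and over $2J$-tuples of indices $j$.
Write $\Theta=\Theta_1+\Theta_2$, where $\Theta_1$ comes from the tuples in
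which no index occurs exactly once. Both parts are class functions. Such a tuple
has at most $J$ distinct entries, so there are at most $J^{2J}J^{bJ}$ of them.
Hence $|\Theta_1|\le(\dim\rho)^{2J}J^{(2-b)J}$, and $[\Theta_1]$ satisfies the
stated bound.

Whether $\gamma$ splits at $P$ depends only on the coset $\gamma\Delta'$, and so
do the vertices $v_\omega(j)$. Fix a coset $\gamma_1\Delta'$ that splits, an
orientation, and a tuple occurring in $\Theta_2$, with vertices
$v_1,\ldots,v_{2J}$. On this coset the corresponding term is $\Tr\tau(\gamma)$,
where
$$
\tau=\rho^{v_1}\otimes\cdots\otimes\rho^{v_J}\otimes
\overline\rho^{\,v_{J+1}}\otimes\cdots\otimes\overline\rho^{\,v_{2J}}.
$$
Let $\theta$ be the map of Proposition~\ref{prop:gap} for the distinct vertices
among the $v_k$. Then $\tau|_{\Delta'}$ factors through the surjection $\theta$.
Some vertex occurs only once, and the corresponding factor $Q$ acts by a
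multiple of $\rho|_\Delta$. So $\tau$ has no $\Delta'$-invariant vector.

Let $\Pi=\Ind_{\Delta'}^\Lambda\tau$. By Frobenius reciprocity, each irreducible
constituent $\sigma$ of $\Pi$ is non-trivial and occurs in
$\ell^2(\Lambda/\ker\theta)$. By Proposition~\ref{prop:gap}, we may apply
\eqref{eqn:wide} with $s=1-J^{-C_0}$ and
$q\le[\Lambda:\Delta']\,|Q|^{2J}=J^{o(J)}$. Since $x^{s-1}\le e^{-J^2}$, this
gives
\begin{equation}\label{eqn:sigma}
[\Tr\sigma]\ll x^{\frac34}J^{-bJ/2+o(J)}.
\end{equation}

Let $\mathrm{pr}$ be the projection of $\Pi$ onto its defining copy of $\tau$,
and put $X=\tau(\gamma_1)\,\mathrm{pr}\,\Pi(\gamma_1^{-1})$. Then $\|X\|\le1$,
and $\Tr(X\Pi(\gamma))$ equals $\Tr\tau(\gamma)$ on $\gamma_1\Delta'$ and $0$
elsewhere. By Schur's lemma, the average of this function under conjugation is
$\sum_\sigma c_\sigma\Tr\sigma$, with $\sum|c_\sigma|\le\dim\Pi=J^{o(J)}$. Now
sum over the $J^{o(J)}$ cosets and average over orientations and tuples. As
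$\Theta_2$ equals its own average under conjugation, $[\Theta_2]$ also satisfies
\eqref{eqn:sigma}.
\end{proof}

Combining the two lemmas with \eqref{eqn:mass} and H\"older's inequality, we
find that
$$
|\langle1_P\Tr\rho\rangle|
\le\langle1\rangle^{1-\frac1{2J}}\langle\Theta\rangle^{\frac1{2J}}
\ll x^{\frac34}L^{A+2}J^{\frac32-\frac b4}\ll x^{\frac34}L^{-A-1}.
$$
Summing over the $m\ll\log L$ systems proves \eqref{eqn:goal}.
\qed

\subsection{Proof of Theorem~\ref{thm:main2}}
Now $\rho$ is trivial on $\Delta$. Let $0\le y\le x$ and $H=1+yx^{-1/2}$. Put
$Y=H^{3/4}x^{1/4}$, or $Y=Hx^\vartheta$ for the second assertion, in which we
may assume that $\vartheta\le\frac14$. We will show that, for some constant
$c_\rho$,
\begin{equation}\label{eqn:short}
\Psi(x+y,\rho)-\Psi(x,\rho)=c_\rho y+O\bigl(x^{\frac12+\varepsilon}Y^{\frac12}\bigr).
\end{equation}
Granting this, we have $\Psi(x,\rho)=c_\rho x+o(x)$, so
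$c_\rho=\dim\rho^\Lambda$ by Corollary~\ref{cor:smooth} with $T=1$. By
\eqref{eqn:selberg}, every $s_j\ne1$ is at most $\frac{39}{64}<\frac23$.
Inserting \eqref{eqn:short} in Corollary~\ref{cor:smooth}, for
$T\le x^{1/2}$ and with $H\ll x^{1/2}/T$, we get
$$
\Psi(x,\rho)-c_\rho x\ll x^{\frac{39}{64}}+x^{\frac12}T
+\begin{cases}
x^{\frac{13}{16}+\varepsilon}T^{-\frac38}&\mbox{in the first case},\\
x^{\frac34+\frac\vartheta2+\varepsilon}T^{-\frac12}&\mbox{in the second}.
\end{cases}
$$
The choices $T=x^{5/22}$ and $T=x^{1/6+\vartheta/3}$ then give the theorem.

The left-hand side of \eqref{eqn:short} is
$[\Lambda:\Delta]^{-1}\sum_c\Tr\rho(c)\sum_t\mu(t)$, where $|t_1|\asymp x^{1/2}$
lies in an interval of length $O(H)$. We treat each $c$ separately, and by
\eqref{eqn:mubound} and \eqref{eqn:box} we may assume that $y\ge x^{1/2}$.

Each field $E$ arises from $O(\log x)$ values of $t$, uniformly in $E$. To see
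this, note that $t$ is the trace of an integer of $E$ of relative norm $\nu$.
Such integers generate $O(1)$ ideals. The units of relative norm $1$ have
absolute value $1$ at the complex places. So they form a group $\pm\epsilon^\Z$,
and $\log|\epsilon|\gg1$ at a real place, by Northcott's theorem.

In particular, the exceptional fields in Proposition~\ref{prop:hyp} contribute
$O(x^{1/2+\varepsilon})$. With the same error, we may replace the cutoff in $t_1$
by a function $w$ smoothed at scale $1$. It remains to evaluate
\begin{equation}\label{eqn:tsum}
\sum_{t\in\fo}W(t)\delta(t)\mathcal{L}(t),\qquad
W(t)=w(t_1)D_1^{\frac12}\prod_{i\ge2}\max(0,-D_i)^{\frac12}.
\end{equation}
The substitution $|t_1|=\sqrt{\nu_1}(u^{1/2}+u^{-1/2})$ shows that $\int W$ is a
constant times $y$, up to $O(x^{1/2})$. Moreover,
$$
\widehat W(\xi)\ll\frac{x^{1/2}H}{(1+H|\xi_1|)(1+|\xi_1|)}
\prod_{i\ge2}(1+|\xi_i|)^{-\frac32}.
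$$
Summing over dyadic boxes by \eqref{eqn:box}, we obtain, for any fractional
ideal $\fa$,
\begin{equation}\label{eqn:dual}
\sum_{0\ne\xi\in\fa^{-1}}|\widehat W(\xi)|\ll x^{\frac12}\,\N\fa\,\log x.
\end{equation}

Next we truncate the $L$-values. Shifting a contour to the critical line, we have
\begin{equation}\label{eqn:trunc}
L(1,\chi_{D,\ff})=\sum_\fq\frac{\chi_{D,\ff}(\fq)}{\N\fq}e^{-\N\fq/Y}
+O\Bigl(x^\varepsilon Y^{-\frac12}
\int_\R\bigl|L(\tfrac12+i\tau,\chi)\bigr|e^{-|\tau|}\,d\tau\Bigr).
\end{equation}
There are $O(H)$ values of $t$, and $\N\fd\ll x$. Hence, in the second case, the
error contributes $O(x^{1/2+\varepsilon}Y^{1/2})$ to \eqref{eqn:tsum}. In the
first case we use the large sieve of Goldmakher and Louvel \cite{gl}: for
$a_\fq$ supported on squarefree ideals of norm at most $Z$,
$$
\sum_{\substack{\chi\ \mathrm{quadratic}\\\N\fd\le X}}
\Bigl|\sum_\fq a_\fq\chi(\fq)\Bigr|^2
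\ll(XZ)^\varepsilon(X+Z)\sum_\fq|a_\fq|^2.
$$
(They state this for a quadratic Hecke family. Every quadratic character is the
twist of a member of that family by one of finitely many characters.) Applied to
the square of the approximate functional equation, as in \cite[Thm.~2]{hb}, it
yields
$$
\sum_{\N\fd\le X}\bigl|L(\tfrac12+i\tau,\chi)\bigr|^4
\ll X^{1+\varepsilon}(1+|\tau|)^{O(1)}.
$$
Each $\chi$ occurs $O(\log x)$ times, so H\"older's inequality bounds the
contribution of the error by
$x^{1/2+\varepsilon}Y^{-1/2}H^{3/4}x^{1/4}=x^{1/2+\varepsilon}Y^{1/2}$ once more.

For the main term of \eqref{eqn:trunc}, fix $\ff$ and $\fq$ coprime to $\Sigma$,
with $\N\ff\le x$. Let $\fb$ be the product of the primes dividing $\fq$ to odd
order. Put $u(t)=\chi_{D,\ff}(\fq)$ if $\ff^2\mid D$, and $u(t)=0$ otherwise. In
terms of Legendre symbols, $u$ is a product of local functions of $t$, one for
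each $\fp\mid\ff\fq$:
\begin{itemize}
\item If $\fp\nmid\fb$, the factor is a signed sum of at most four indicator
functions of residue classes. Its mean is at most $1$, and at most
$2\N\fp^{-2\ord_\fp(\ff)}$.
\item If $\fp\mid\fb$ and $\fp\nmid\ff$, it is
$\bigl(\frac{t^2-4\nu}\fp\bigr)$. This has mean $-\N\fp^{-1}$, and its Fourier
coefficients are at most $2\N\fp^{-1/2}$, by Weil's bound.
\item If $\fp\mid\fb$ and $\fp\mid\ff$, it is supported on at most two classes
modulo $\fp^{2\ord_\fp(\ff)}$. On each class it is the Legendre symbol of a
non-constant linear function of the next $\fp$-adic digit, with mean $0$ and
Fourier coefficients at most $\N\fp^{-1/2}$.
\end{itemize}
On the support of $W$ we have $\ord_\fp(D)\ll\log x$. For $\fp\in\Sigma$, each
set $\{t:\ord_\fp(D)=i\}$ is a union of $O(1)$ classes modulo $\fp^{i+e}$. So we
may replace $\delta$ by a combination, with bounded coefficients, of
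$(\log x)^{O(1)}$ indicator functions of residue classes. This changes its mean
$\overline\delta$ by $O(x^{-1})$.

Thus $\delta u$ is a sum of $O((x\N\fq)^\varepsilon)$ functions, each supported
on a class $t_0+\fa$ and periodic modulo $\fa\fb$, with Fourier coefficients
$O(\N\fb^{-1/2+\varepsilon})$ on that class. Poisson summation and
\eqref{eqn:dual} give
$$
\sum_tW(t)\delta(t)u(t)
=\frac{\overline\delta\,\overline u}{\operatorname{vol}(\R^d/\fo)}\int W
+O\bigl(x^{\frac12+\varepsilon}\N\fq^{\frac12+\varepsilon}\bigr),
$$
where the mean $\overline u$ of $u$ is $O(\N\ff^{-2+\varepsilon}\N\fb^{-1})$.
Multiply by $e^{-\N\fq/Y}/\N(\ff\fq)$ and sum over $\ff$ and $\fq$. The error
terms total $O(x^{1/2+\varepsilon}Y^{1/2})$. The series
$\sum\overline u/\N(\ff\fq)$ converges absolutely, and removing the exponential
and the condition $\N\ff\le x$ changes it by $O(Y^{-1/2})$. Since
$yY^{-1/2}\ll x^{1/2}Y^{1/2}$, this proves \eqref{eqn:short}.
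\qed

\end{document}
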